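# Convergence of the critical driven lattice gas to the Janssen–Schmittmann–Leung–Cardy equation in the Kac limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** The driven lattice gas of Katz, Lebowitz and Spohn is an Ising lattice gas whose particles are pushed around a torus by a uniform field. We study its two-dimensional version with $N$ sites per lattice cell, near the mean field critical point. For every field strength $E\in(0,\infty]$, held fixed as $N\to\infty$, we prove that the rescaled density converges in law to the solution of the anisotropic Burgers equation postulated in 1986 by Janssen and Schmittmann and by Leung and Cardy. In particular, in this limit the current term survives at infinite drive and the transverse order parameter is Gaussian. Both points have been disputed in the physics literature.

The limiting equation is singular, and has neither a maximum principle nor a known invariant measure. We prove that its solutions do not explode, so that the convergence holds for all times.

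## 1. Introduction

This article derives the stochastic partial differential equation

$$\partial_t\varphi=a^2\partial_1^2\varphi+\tau\,\partial_2^2\varphi-\tfrac14\partial_2^4\varphi+a\,\partial_1(\varphi^2)+\sqrt{2g}\,\partial_2\xi \tag{1.1}$$

from a particle system far from equilibrium. The space variable belongs to $\mathbb T^2=(\mathbb R/\mathbb Z)^2$, the noise $\xi$ is white in space and time, $a,g>0$ and $\tau\in\mathbb R$.

The particle system is the driven lattice gas [KLS, SZ], that is, the Kawasaki dynamics of the Ising model with a field $E$ favouring jumps in the first coordinate direction. We consider a Kac-type version. Every vertex of the square lattice is replaced by a cell of $N$ sites, and two sites are neighbours if their cells are. The original model is the case $N=1$. Our main result, Theorem 2.2, says that as $N\to\infty$ the critical density fluctuations converge to (1.1) with $a=\tanh(E/2)$. The field is not scaled to zero, and it may be infinite.

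Equation (1.1) was proposed on grounds of symmetry by Janssen and Schmittmann [JS] and by Leung and Cardy [LC], together with a cubic term and a longitudinal noise that are of lower order in our scaling. Its characteristic prediction is that averages along the field are Gaussian. This disagreed with early simulations, most of which used very large fields. Garrido, de los Santos and Muñoz [GSM, GMS] then argued, by formally expanding a master equation for cell densities, that the current term $\partial_1(\varphi^2)$ disappears at $E=\infty$. The critical behaviour would then be that of a gas driven by a field of random sign. We refer to [S+] for objections, and to [AGMM] and [CGGP] for numerical evidence on the two sides. In the Kac limit, our theorem decides the question in favour of (1.1). It makes no claim about $N=1$; see Remark 2.5.

We know of no earlier rigorous derivation of (1.1), nor of a solution theory for it. The driven gas has been analysed in the limit where jumps along the field are infinitely faster than transverse ones [vBS, KLSZ]. That limit eliminates the variable $x_1$, and the current term with it. The recent limit theorems for the two-dimensional stochastic Burgers equation [CMT] and asymmetric exclusion process [Mo] concern systems without a phase transition. Their invariant measures are explicit and their limits are linear. Non-linear critical fluctuations are known for the reversible Glauber dynamics with Kac interaction in dimensions one [BPRS, FR], two [MW] and three [GMW].

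We follow Da Prato and Debussche [DD] in subtracting the solution of the linearised equation. From Mourrat and Weber [MW] we take the representation of discrete Wick products as iterated martingale integrals, their estimation by the Burkholder–Davis–Gundy inequality, and the modification of the noise after a stopping time. The main additional point in the discrete analysis is the cubic part of the transverse current. It diverges pointwise, and it disappears in the limit because of a cancellation between its contractions.

The other difficulty is to exclude explosion. Hairer and Rosati [HR] did this for the Navier–Stokes equations with white noise, without using an invariant measure. Their solutions have regularity just below $0$. Ours have regularity just below $-1/2$, and the energy estimate has a superlinear right-hand side. We split frequencies at a level depending on the size of the solution, as in [GH, HR], and we compensate the growth by the damping that the Burgers term produces. The damping comes from a cubic functional of the kind used in compensated compactness [Ta, LPT]. A related mechanism was exploited for the Kuramoto–Sivashinsky equation in [GO].

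### 1.1. Structure of the article

Section 2 contains the model and the results. The limiting equation is solved in Section 3. Sections 4 and 5 treat the linearised particle system and its Wick products, and Section 6 completes the proofs. The appendix collects the facts about function spaces that we use.

### 1.2. Notation

For $k\in\mathbb R^2$ we put $|k|=|k_1|^{1/2}+|k_2|$ and $\langle k\rangle=1+|k|$. This length satisfies the triangle inequality, and a ball of radius $r\ge1$ contains $O(r^3)$ points of $\mathbb Z^2$. All function spaces are defined with respect to it. Thus
$$\|f\|_{H^r}^2=\sum_k\langle k\rangle^{2r}|\hat f(k)|^2,$$
so that $\partial_1$ counts as two derivatives. The Besov spaces $\mathcal C^r$ and the operators $\Delta_j,S_j$ are defined in the appendix. We write $\Pi_n$ for the projection on the frequencies $|k|\le n$.

We fix $0<\kappa\le1/100$ and $p>8/\kappa$, and set
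$$\alpha=\tfrac12+\kappa,\qquad\gamma=1-\kappa,\qquad\nu=1+\tfrac\kappa2 .$$
The constants $c,C$, and those implicit in $\lesssim$, may depend on $a,g,\tau,\kappa,p$ and on a time horizon $T$. They never depend on the size of the particle system.

## 2. Setting and main results

Let $L\ge3$ be odd and $\varepsilon=1/L$. The cells are indexed by the grid $\Lambda_\varepsilon\subset\mathbb T^2$ generated by $e_1=(\varepsilon^2,0)$ and $e_2=(0,\varepsilon)$, which has $L^2\times L$ points. For functions on $\Lambda_\varepsilon$ we set
$$\mathsf T_if=f(\cdot+e_i),\quad\nabla_i=\mathsf T_i-1,\quad\nabla_i^-=1-\mathsf T_i^{-1},\quad\mathcal J=\tfrac14\sum_{i=1,2}(\mathsf T_i+\mathsf T_i^{-1}).$$

A configuration is an element $\sigma\in\{-1,1\}^{\Lambda_\varepsilon\times\{1,\dots,N\}}$, where $+1$ stands for a particle. Its magnetisation and energy are
$$m(x)=\frac1N\sum_{j=1}^N\sigma(x,j),\qquad\mathscr H=-\frac N4\sum_{x\in\Lambda_\varepsilon}\sum_{i=1,2}m(x)\,m(x+e_i).$$
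Fix $E\in(0,\infty]$, and put $a=\tanh(E/2)$, $E_1=E$ and $E_2=0$. At inverse temperature $\beta$, a particle in cell $x$ jumps to each empty site of cell $x\pm e_i$ at the heat bath rate
$$\frac1N\Big(1+\tanh\frac{\pm E_i-\beta\,\Delta\mathscr H}{2}\Big),$$
where $\Delta\mathscr H$ is the change in energy. If $E=\infty$, jumps against the field are forbidden.

Consider a bond $b=(x,i)$, and write $m=m(x)$, $m'=m(x+e_i)$ and $\theta=\beta\nabla_i\mathcal Jm(x)+E_i/2$. Forward and backward jumps across $b$ have $\Delta\mathscr H=\mp2\nabla_i\mathcal Jm(x)+1/N$. Their total rates are therefore
$$c_b^\pm=\tfrac N4(1\pm m)(1\mp m')\big(1+\tanh(\pm\theta-\tfrac\beta{2N})\big).$$
With $t_\pm=\frac12[\tanh(\theta-\frac\beta{2N})\pm\tanh(\theta+\frac\beta{2N})]$, we obtain
$$\begin{aligned}J_i(x)&:=\tfrac2N(c_b^+-c_b^-)=(m-m')(1+t_-)+(1-mm')\,t_+,\\ r_b&:=\tfrac2N(c_b^++c_b^-)=(1-mm')(1+t_-)+(m-m')\,t_+.\end{aligned}$$
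The drift of $m$ is $-\nabla_1^-J_1-\nabla_2^-J_2$. Let $\mu=\max|m|$. Then $|r_b-1|\lesssim\mu+1/N$, and Taylor's formula gives
$$\begin{aligned}J_1&=a-\nabla_1\big(1-(1-a^2)\beta\mathcal J\big)m-aB(m,m)+O(\mu^3+\mu/N+N^{-2}),\\ J_2&=-\nabla_2(1-\beta\mathcal J)m+\tfrac{\beta}{2N}\nabla_2m-\Gamma(m)+O(\mu^5+\mu^3/N+N^{-2}),\end{aligned}\tag{2.1}$$
where
$$\begin{aligned}B(f,h)&=\tfrac12(f\,\mathsf T_1h+h\,\mathsf T_1f)+(1-a^2)\beta^2(\nabla_1\mathcal Jf)(\nabla_1\mathcal Jh),\\ \Gamma(f)&=\beta f\,(\mathsf T_2f)(\nabla_2\mathcal Jf)+\tfrac{\beta^3}3(\nabla_2\mathcal Jf)^3.\end{aligned}$$
The first term of $B$ comes from the exclusion rule, which is why it persists at $E=\infty$.

### 2.1. Rescaled dynamics

We let $L$ and $N$ tend to infinity with
$$g_\varepsilon:=L^3/N\to g\in(0,\infty),\qquad\beta=1-\tau\varepsilon^2, \tag{2.2}$$
and we study the field
$$\varphi_\varepsilon(t,x)=\varepsilon^{-2}m(\varepsilon^{-4}t,x).$$
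A function on $\Lambda_\varepsilon$ is identified with the trigonometric polynomial that interpolates it and has frequencies in $\mathbb B_\varepsilon=\{k\in\mathbb Z^2:|k_1|<L^2/2,\ |k_2|<L/2\}$. Note that $\langle k\rangle\lesssim\varepsilon^{-1}$ on $\mathbb B_\varepsilon$. Products and $L^q$ norms of such functions are taken on the grid, with its uniform probability measure. For $q=2$, the norms on the grid and on $\mathbb T^2$ agree.

Define the stopping time
$$\vartheta=\inf\{t\ge0:\|\varphi_\varepsilon(t)\|_\infty>\varepsilon^{-3/5}\},$$
and let $\eta=\varepsilon^2\sqrt{2/N}$, which is of order $\varepsilon^{7/2}$. For $t\le\vartheta$, let $W_b(t)$ be $\eta$ times the compensated net number of jumps across $b$ up to time $\varepsilon^{-4}t$. After $\vartheta$, we let the $W_b$ make jumps of $+\eta$ and $-\eta$ independently, each at rate $1/(2\eta^2)$, and we set $r_b=1$.

The $W_b$ are then martingales of finite variation without common jumps. Each has jumps of size $\eta$ at total rate $\eta^{-2}r_b$. Since $\mu\le\varepsilon^{7/5}$ before $\vartheta$, we have at all times
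$$d\langle W_b\rangle=r_b\,dt,\qquad|r_b-1|\lesssim\varepsilon^{7/5}. \tag{2.3}$$

Put $D_1=\varepsilon^{-2}\nabla_1^-$ and $D_2=\varepsilon^{-1}\nabla_2^-$. By (2.1), up to time $\vartheta$,
$$\begin{aligned}d\varphi_\varepsilon=\Big[&-A_\varepsilon\varphi_\varepsilon+D_1\big(aB(\varphi_\varepsilon,\varphi_\varepsilon)+\rho_1\big)\\&+D_2\big(\varepsilon\Gamma(\varphi_\varepsilon)-\tfrac{\beta g_\varepsilon}2\nabla_2\varphi_\varepsilon+\rho_2\big)\Big]dt+d\mathcal M,\end{aligned}\tag{2.4}$$
where $\|\rho_1\|_\infty+\|\rho_2\|_\infty\lesssim\varepsilon^{1/5}$ and
$$\mathcal M=-\sqrt{2g_\varepsilon}\,\varepsilon^{-3/2}\big(\varepsilon D_1W_{(\cdot,1)}+D_2W_{(\cdot,2)}\big). \tag{2.5}$$
The operator $A_\varepsilon$ is a combination of boundedly many shifts with coefficients $O(\varepsilon^{-4})$. With $s_1=\sin^2(\pi\varepsilon^2k_1)$ and $s_2=\sin^2(\pi\varepsilon k_2)$, its symbol is
$$A_\varepsilon(k)=4\varepsilon^{-4}\Big[s_1\big(1-(1-a^2)\beta(1-s_1-s_2)\big)+s_2\big(\tau\varepsilon^2+\beta(s_1+s_2)\big)\Big].$$
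For each $k$, this converges to the symbol of
$$A=-a^2\partial_1^2-\tau\partial_2^2+\tfrac14\partial_2^4 .$$
For small $\varepsilon$ we have $1-(1-a^2)\beta\ge a^2/2$, and hence
$$A_\varepsilon(k)\ge c\langle k\rangle^4-C\qquad(k\in\mathbb B_\varepsilon). \tag{2.6}$$
The symbol of $A$ satisfies the same bound on $\mathbb Z^2$.

### 2.2. Main results

The first theorem gives a meaning to (1.1) for all times.

**Theorem 2.1.** *Let $\varphi_0\in H^\gamma$, and let $\varphi^n$ solve (1.1) with initial datum $\varphi_0$ and with $\xi$ replaced by $\Pi_n\xi$. For every $T>0$, the sequence $\varphi^n$ converges in probability in $C([0,T],H^{-\alpha})$.*

We call the limit $\varphi$ the solution of (1.1).

**Theorem 2.2.** *Let $E\in(0,\infty]$ and assume (2.2). Suppose that the initial configurations are deterministic and that $\varphi_\varepsilon(0)\to\varphi_0$ in $H^\gamma$. Then $\varphi_\varepsilon$ converges in law, in the Skorokhod space $D(\mathbb R_+,H^{-\alpha})$, to the solution $\varphi$ of (1.1) with $a=\tanh(E/2)$ and initial datum $\varphi_0$.*

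**Corollary 2.3.** *In the setting of Theorem 2.2, the following statements hold.*

1. *The transverse modes $\hat\varphi_\varepsilon(t,(0,\ell))$, $\ell\ge1$, converge jointly in law to independent complex Ornstein–Uhlenbeck processes whose laws do not depend on $E$. If $\tau>-\pi^2\ell^2$, the $\ell$-th process has stationary variance $g/(\tau+\pi^2\ell^2)$.*
2. *If $\varphi_0=\cos2\pi x_2+\cos2\pi(x_1+x_2)$, then $t^{-1}\hat\varphi(t,(1,0))\to i\pi a$ in probability as $t\downarrow0$.*

The first part is the Gaussian prediction tested in [CGGP]. The second shows that the current term can be observed. Indeed, under any equation of the form $\partial_t\varphi=c\,\partial_1^2\varphi+\partial_2(\cdots)$, this mode would remain zero.

*Remark 2.4.* One may start, for example, with every cell exactly half filled. Every $\varphi_0\in H^\gamma$ can occur, since rounding $m$ to an admissible value changes $\varphi_\varepsilon(0)$ by $O(\varepsilon)$ on the grid, hence by $O(\varepsilon^\kappa)$ in $H^\gamma$.

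*Remark 2.5.* We take the limit (2.2) on bounded time intervals, and we do not prove convergence of the stationary states. The anisotropy exponent predicted in [JS, LC] for fixed $N$ concerns the large-scale behaviour of (1.1), which we do not study.

## 3. Analysis of the limiting equation

Let $X$ solve $(\partial_t+A)X=\sqrt{2g}\,\partial_2\xi$ with $X(0)=0$. Put $X^n=\Pi_nX$ and $Q^n=(X^n)^2-\mathbb E(X^n)^2$. The Fourier modes of $X$ are Ornstein–Uhlenbeck processes, and
$$\mathbb E|\hat X(t,k)|^2\lesssim\langle k\rangle^{-2},\qquad\mathbb E|\hat X(t,k)-\hat X(s,k)|^2\lesssim\langle k\rangle^{\kappa-2}|t-s|^{\kappa/4}.$$
By Gaussian moment bounds, (A.3) and Kolmogorov's criterion, $X^n\to X$ in probability in $C([0,T],\mathcal C^{-\alpha})$. By Wick's formula, (A.4) and Gaussian hypercontractivity, $Q^n$ converges in $L^p(\Omega\times[0,T],H^{-\nu})$ to a limit $Q$.

Since $\partial_1$ annihilates constants, we look for $\varphi$ in the form $X+v$, where
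$$(\partial_t+A)v=a\,\partial_1(v^2+2Xv+Q),\qquad v(0)=\varphi_0. \tag{3.1}$$
We solve this equation deterministically.

**Proposition 3.1.** *Let $X\in L^\infty([0,T],\mathcal C^{-\alpha})$, $Q\in L^p([0,T],H^{-\nu})$ and $\varphi_0\in H^\gamma$. Then (3.1) has a unique mild solution $v\in C([0,T],H^\gamma)$, and $v$ depends continuously on $(X,Q)$.*

Theorem 2.1 follows, because $\varphi^n-X^n$ is the solution associated with $(X^n,Q^n)$. The proof of the proposition rests on the next lemma. Interpolation alone would give it with $M^2$ in place of $M^{4/3}$. The improvement is due to the Burgers term.

**Lemma 3.2.** *Let $I$ be a compact interval and $F\in L^2(I\times\mathbb T^2)$. Suppose that $u\in C(I,L^2)\cap L^2(I,H^2)$ has zero mean in $x_1$ and solves*
$$(\partial_t+A)u=a\,\partial_1(u^2+F). \tag{3.2}$$
*If $M\ge1$ and $\sup_I\|u\|_2\le M$, then*
$$\int_I\|u\|_4^4\lesssim M^{4/3}\Big(M^2+\int_I\|u\|_{H^2}^2+\int_I\|F\|_2^2\Big).$$

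*Proof.* Let $K\ge1$. Denote by $P$ the projection on the frequencies $|k_2|\le K$, and by $P_0$ the projection on those that also satisfy $k_1\ne0$. Put $\Psi=\partial_1^{-1}Pu$. Since $\sum_{k_1\ne0,|k_2|\le K}k_1^{-2}\lesssim K$, the Cauchy–Schwarz inequality gives
$$\|\Psi\|_\infty\lesssim K^{1/2}M,\qquad\|\partial_2^2\Psi\|_\infty\lesssim K^{1/2}\|u\|_{H^2}. \tag{3.3}$$
By (A.1) and interpolation, $u'=u-Pu$ satisfies
$$\|u'\|_4^4\lesssim K^{-1}\|u\|_{H^1}^4\lesssim K^{-1}M^2\|u\|_{H^2}^2. \tag{3.4}$$
In the same way, $u\in L^4(I\times\mathbb T^2)$, so $\partial_tu\in L^2(I,H^{-2})$.

We differentiate the functional $\int\Psi u^2$. Its gradient $2\Psi u-\partial_1^{-1}P_0(u^2)$ is a bounded quadratic map from $C(I,L^2)\cap L^2(I,H^2)$ to $L^2(I,H^2)$. The chain rule is therefore justified by applying it to $\Pi_nu$ and letting $n\to\infty$. We have $(\partial_t+A)\Psi=aP_0(u^2+F)$ and $2u\,\partial_1(u^2)=\frac43\partial_1(u^3)$. Hence
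$$\begin{aligned}\frac d{dt}\int\Psi u^2={}&a\int u^2P_0(u^2)-\frac{4a}3\int u^3Pu\\&+a\int u^2P_0F-2a\int(u\,Pu+\Psi\,\partial_1u)F\\&-\int(u^2A\Psi+2\Psi u\,Au).\end{aligned}$$
Since $P_0$ is an orthogonal projection, the first line is at most
$$-\tfrac a3\|u\|_4^4+C\|u'\|_4\|u\|_4^3.$$
For the third line, integration by parts gives
$$\begin{aligned}-\int(u^2\partial_1^2\Psi+2\Psi u\,\partial_1^2u)&=4\int u\,(Pu)\,\partial_1u+2\int\Psi(\partial_1u)^2,\\ \int(u^2\partial_2^4\Psi+2\Psi u\,\partial_2^4u)&=4\int(\partial_2^2\Psi)\,u\,\partial_2^2u+2\int\Psi(\partial_2^2u)^2.\end{aligned}$$
The terms containing $\tau$ are $O(K^{1/2}M\|u\|_{H^2}^2)$ directly from (3.3). Using (3.3) again, the second and third lines together are bounded by a constant times
$$\|u\|_4\big(\|u\|_4+\|u'\|_4\big)\big(\|u\|_{H^2}+\|F\|_2\big)+K^{1/2}M\big(\|u\|_{H^2}^2+\|F\|_2^2\big).$$
Young's inequality and (3.4) now yield
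$$\frac d{dt}\int\Psi u^2+\frac a6\|u\|_4^4\le C\big(K^{-1}M^2+K^{1/2}M\big)\big(\|u\|_{H^2}^2+\|F\|_2^2\big).$$
Integrate over $I$, use $|\int\Psi u^2|\lesssim K^{1/2}M^3$, and choose $K=M^{2/3}$. ∎

*Proof of Proposition 3.1.* In this proof, constants may also depend on the data.

*Step 1: local theory.* Since $\gamma+2+\nu=4-\kappa/2$, the lower bound on the symbol of $A$ gives
$$\begin{aligned}\Big\|\int_0^te^{-(t-s)A}f(s)\,ds\Big\|_{H^\gamma}&\lesssim\int_0^t(t-s)^{\frac\kappa8-1}\|f(s)\|_{H^{-2-\nu}}\,ds\\&\lesssim t^{\frac\kappa8-\frac1p}\|f\|_{L^p([0,t],H^{-2-\nu})}.\end{aligned}\tag{3.5}$$
By Lemma A.1 and the embedding $H^\gamma\subset\mathcal C^{-\alpha}$, the map $v\mapsto(2X+v)v$ is Lipschitz from bounded subsets of $H^\gamma$ to $H^{-\gamma}$. The contraction principle gives a unique maximal solution, which can be continued as long as $\|v\|_{H^\gamma}$ stays bounded.

The embedding $H^\gamma\subset L^4$ also gives
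$$\|v^2\|_{H^{-\gamma}}\lesssim\|v^2\|_{4/3}\lesssim\|v\|_2\|v\|_{H^\gamma}.$$
By (3.5) and Gronwall's lemma, it is therefore enough to bound $\|v\|_2$.

We may assume that $\varphi_0=0$. Indeed, with $y=e^{-tA}\varphi_0$, the function $v-y$ solves (3.1) with data $X+y$ and $Q+(2X+y)y$. After this reduction, $v$ has zero mean in $x_1$.

*Step 2: decomposition.* Suppose that $\|v\|_2$ reaches a large value $M$ for the first time at $t_1$. Set $\delta=M^{-3/5}$, and choose $\lambda=2^{j_0}\in[M^{1/2},2M^{1/2})$. Take any $t_0\ge0$ in $[t_1-\delta,t_1)$, and put $I=[t_0,t_1]$. All bounds below are uniform in $t_0$, and $o(\cdot)$ refers to $M\to\infty$.

Write $Xv=\mathcal Pv+\mathcal Rv$, where
$$\mathcal Pv=\sum_{j>j_0}\Delta_jX\;S_{j-4}v,\qquad\mathcal Rv=(S_{j_0}X)v+\sum_{j>j_0}\Delta_jX\,(1-S_{j-4})v.$$
Let $w$ solve
$$(\partial_t+A)w=a\,\partial_1(2\mathcal Pv+Q),\qquad w(t_0)=0.$$
The $j$-th summand of $\mathcal Pv$ has frequencies in $2^{j-2}<|k|<2^{j+2}$. Thus $\Delta_l\mathcal Pv=0$ for $l<j_0-1$, and $\|\Delta_l\mathcal Pv\|_q\lesssim2^{\alpha l}\|v\|_q$ for $q=2,4$. By (A.2) and Young's inequality in time, applying $\partial_1$ and integrating against the semigroup gains a factor $2^{-2l}$. The contribution of $Q$ is bounded in $H^\gamma$ by (3.5). As $\gamma+\alpha-2=-1/2$, summation over $l$ gives
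$$\sup_I\|w\|_{H^\gamma}\lesssim\lambda^{-1/2}M+1=o(M), \tag{3.6}$$
$$\|w\|_{L^4(I\times\mathbb T^2)}\lesssim\lambda^{\alpha-2}\|v\|_{L^4(I\times\mathbb T^2)}+1. \tag{3.7}$$

The function $u=v-w$ has zero mean in $x_1$, and it solves (3.2) with
$$u(t_0)=v(t_0),\qquad F=2uw+w^2+2\mathcal Rv.$$
Since $v\in C(I,H^\gamma)$, the function $u^2+F=v^2+2\mathcal Rv$ belongs to $L^\infty(I,L^2)$. Linear theory then shows that $u\in C(I,L^2)\cap L^2(I,H^2)$. Also $\sup_I\|u\|_2\le2M$ for large $M$.

*Step 3: estimates on $I$.* Consider the finite quantities
$$\mathcal U=\int_I\|u\|_4^4,\qquad\mathcal D=\int_I\|u\|_{H^2}^2,\qquad\mathcal F=\int_I\|F\|_2^2.$$
For large $M$, (3.7) implies $\|w\|_{L^4(I\times\mathbb T^2)}\lesssim\lambda^{\alpha-2}\mathcal U^{1/4}+1$. Inserting $v=u+w$ in the sum that defines $\mathcal Rv$, and using (3.6), we get
$$\|\mathcal Rv\|_2\lesssim\lambda^\alpha M+\lambda^{\alpha-2}\|u\|_{H^2}+\lambda^{\alpha-\gamma}\|w\|_{H^\gamma}\lesssim\lambda^\alpha M+\lambda^{\alpha-2}\|u\|_{H^2}.$$
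Consequently,
$$\mathcal F\lesssim\delta M^{2+\alpha}+M^{\alpha-2}(\mathcal U+\mathcal D)+\mathcal U^{1/2}+1. \tag{3.8}$$
Next we test (3.2) against $u$. Since $\int u\,\partial_1(u^2)=0$, we obtain
$$\|u(t_1)\|_2^2+c\,\mathcal D\le\|v(t_0)\|_2^2+C\delta M^2+C\mathcal F. \tag{3.9}$$
Hence $\mathcal D\lesssim M^2+\mathcal F$, and Lemma 3.2 gives $\mathcal U\lesssim M^{4/3}(M^2+\mathcal F)$. Substituting in (3.8), we find
$$\mathcal F\lesssim\big(M^{\alpha-3/5}+M^{\alpha-2/3}+M^{-1/3}\big)(M^2+\mathcal F).$$
As $\alpha<3/5$, it follows that $\mathcal F=o(M^2)$. Together with (3.9) and (3.6), this proves
$$\mathcal U\lesssim M^{10/3},\qquad\|v(t_0)\|_2\ge(1-o(1))M. \tag{3.10}$$

*Step 4: conclusion.* The second bound in (3.10) holds for every admissible $t_0$. It fails for $t_0=0$, so $t_1>\delta$. Now take $t_0=t_1-\delta$. The same bound and (3.6) give $\|u(t)\|_2\ge M/2$ throughout $I$. Therefore
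$$\mathcal U\ge\delta M^4/16=M^{17/5}/16.$$
Since $17/5>10/3$, this contradicts (3.10) for large $M$. Thus $\|v\|_2$ is bounded, and the solution exists on $[0,T]$.

Finally, let $(X_n,Q_n)\to(X,Q)$, with solutions $v_n$, and put $d_n=\|v_n-v\|_{H^\gamma}$. Until $d_n$ reaches $1$, (3.5) and Lemma A.1 give $d_n(t)^p\le o(1)+C\int_0^td_n^p$ as $n\to\infty$. By Gronwall's lemma, $d_n\to0$ uniformly on $[0,T]$. ∎

## 4. Bounds for the linearised particle system

Define
$$X_\varepsilon(t)=\int_0^te^{-(t-s)A_\varepsilon}\,d\mathcal M(s).$$
By (2.5), $\hat{\mathcal M}(t,k)=\sum_b\omega_k(b)W_b(t)$, where
$$\omega_k(x,i)=d_i(k)\,\varepsilon^{3/2}e^{-2\pi\mathrm ik\cdot x},\qquad(d_1,d_2)=-\sqrt{2g_\varepsilon}\,(\varepsilon\hat D_1,\hat D_2).$$
The vectors $\omega_k$, $k\in\mathbb B_\varepsilon$, are orthogonal in the $\ell^2$ space over bonds, and $\|\omega_k\|^2\lesssim\langle k\rangle^2$.

Fix $t\le T$. For $s\le t$, introduce the martingales
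$$R_k(s)=\int_0^se^{-(t-s')A_\varepsilon(k)}\,d\hat{\mathcal M}(s',k),$$
so that $R_k(t)=\hat X_\varepsilon(t,k)$. For $f:\mathbb B_\varepsilon^\ell\to\mathbb C$, set
$$I_\ell f(s)=\sum_{k^1,\dots,k^\ell}f(k^1,\dots,k^\ell)\int_{0<s_1<\dots<s_\ell\le s}dR_{k^1}(s_1)\cdots dR_{k^\ell}(s_\ell),$$
$$\|f\|_*^2=\sum_{k^1,\dots,k^\ell}|f(k^1,\dots,k^\ell)|^2\prod_j\langle k^j\rangle^{-2}.$$

We use the following form of the Burkholder–Davis–Gundy inequality [LLP]. For a square integrable martingale $Z$ started at zero,
$$\mathbb E\sup_{s\le t}|Z_s|^p\lesssim\mathbb E\langle Z\rangle_t^{p/2}+\mathbb E\sup_{s\le t}|Z_s-Z_{s-}|^p. \tag{4.1}$$
The induction in the next proof is that of [MW, Lemma 4.1]. In the present setting the jump terms can be absorbed in the main term.

**Lemma 4.1.** *For each $\ell$, we have $\mathbb E\sup_{s\le t}|I_\ell f(s)|^p\lesssim\|f\|_*^p$.*

*Proof.* The case $\ell=0$, with $I_0f=f$, is trivial. For $\ell\ge1$,
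$$I_\ell f=\sum_b\int_0^\cdot I_{\ell-1}f_{s,b}(s-)\,dW_b(s),\qquad f_{s,b}=\sum_kf(\cdot,k)\,e^{-(t-s)A_\varepsilon(k)}\omega_k(b).$$
Put $h(s)^2=\sum_b\|f_{s,b}\|_*^2$. The orthogonality of the $\omega_k$, (2.6) and the bound $\langle k\rangle\lesssim\varepsilon^{-1}$ give
$$\int_0^th^2\lesssim\|f\|_*^2,\qquad\sup_{s\le t}h(s)\lesssim\varepsilon^{-2}\|f\|_*.$$
By (2.3), Minkowski's inequality and the induction hypothesis, the first term on the right of (4.1) is $\lesssim(\int h^2)^{p/2}$. In the second term, bound the supremum by the sum over all jumps, and pass to the compensator. The result is at most a constant times
$$\eta^{p-2}\int_0^t\sum_b\|f_{s,b}\|_*^p\,ds\le\eta^{p-2}\int_0^th^p\lesssim(\eta\varepsilon^{-2})^{p-2}\|f\|_*^p.$$
This suffices, since $\eta\varepsilon^{-2}=\sqrt{2/N}$. ∎

**Lemma 4.2.** *We have $\varepsilon^\alpha\sup_{t\le T}\|X_\varepsilon(t)\|_\infty\to0$ in probability. Moreover, uniformly in $\varepsilon$,*
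$$\lim_{n\to\infty}\Big(\mathbb E\sup_{t\le T}\|(1-\Pi_n)X_\varepsilon\|_{H^{-\alpha}}^2+\mathbb E\int_0^T\|(1-\Pi_n)X_\varepsilon\|_{\mathcal C^{-\alpha}}^p\Big)=0.$$

*Proof.* Divide $[0,T]$ into $O(\varepsilon^{-4})$ intervals of length at most $\varepsilon^4$. On an interval with right endpoint $t$, we have $X_\varepsilon(s)=e^{(t-s)A_\varepsilon}R(s)$, where $R(s,x)=\sum_ke^{2\pi\mathrm ik\cdot x}R_k(s)$. The operators $e^{(t-s)A_\varepsilon}$ are uniformly bounded on $L^\infty(\Lambda_\varepsilon)$. Apply Lemma 4.1, using $\sum_{\mathbb B_\varepsilon}\langle k\rangle^{-2}\lesssim\varepsilon^{-1}$, and sum over intervals and grid points. This gives
$$\mathbb E\sup_{t\le T}\|X_\varepsilon\|_\infty^p\lesssim\varepsilon^{-7-p/2},$$
which proves the first claim because $\kappa p>8$.

For a single mode, the same argument with intervals of length at most $(1+|A_\varepsilon(k)|)^{-1}$ applies. Since $|A_\varepsilon(k)|\lesssim\langle k\rangle^4$, it gives $\mathbb E\sup_{t\le T}|\hat X_\varepsilon(t,k)|^2\lesssim\langle k\rangle^{8/p-2}$. This is summable against $\langle k\rangle^{-2\alpha}$.

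Finally, Lemma 4.1 gives $\mathbb E|\Delta_j(1-\Pi_n)X_\varepsilon(t,x)|^p\lesssim2^{jp/2}$ for all $x\in\mathbb T^2$, and the left side vanishes if $2^{j+1}\le n$. We conclude by (A.3). ∎

We now turn to Wick products. Let $U_1,U_2,U_3$ be chosen among
$$1,\quad\mathsf T_1,\quad\mathsf T_2,\quad\nabla_1\mathcal J,\quad\nabla_2\mathcal J, \tag{4.2}$$
possibly composed with $\Pi_n$, and put $Y_j=U_jX_\varepsilon$. For fixed $t$ and $x\in\Lambda_\varepsilon$, the value $Y_j(t,x)$ is the terminal value of the real martingale
$$y_j(s)=\sum_k\hat U_j(k)e^{2\pi\mathrm ik\cdot x}R_k(s)=:\sum_b\int_0^sG_j(s',b)\,dW_b(s').$$
We define ${:}Y_1\cdots Y_\ell{:}\,(t,x)$ as the integral of $dy_1(s_1)\cdots dy_\ell(s_\ell)$ over the pairwise distinct times in $(0,t]^\ell$. The $y_j$ have finite variation, so inclusion–exclusion over the diagonals gives
$$\begin{aligned}Y_1Y_2&={:}Y_1Y_2{:}+[y_1,y_2]_t,\\ Y_1Y_2Y_3&={:}Y_1Y_2Y_3{:}+\sum_{\rm cyc}[y_1,y_2]_t\,Y_3-2\mathfrak j.\end{aligned}\tag{4.3}$$
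Here $\sum_{\rm cyc}$ runs over the three cyclic permutations of the indices, and $\mathfrak j$ is the sum, over all jump times up to $t$, of the product of the jumps of $y_1,y_2,y_3$.

We decompose $[y_1,y_2]_t=\mathfrak c_{12}(t)+\mathfrak e_{12}(t,x)$, where
$$\mathfrak c_{12}(t)=\sum_b\int_0^tG_1G_2\,ds=\sum_k\hat U_1(k)\overline{\hat U_2(k)}\,V_t(k), \tag{4.4}$$
$$V_t(k)=\|\omega_k\|^2\int_0^te^{-2sA_\varepsilon(k)}ds.$$
The function $V_t$ is even, and $V_t(k)\lesssim\langle k\rangle^{-2}$. Thus $\mathfrak c_{12}$ is deterministic, independent of $x$, and $O(\varepsilon^{-1})$.

**Lemma 4.3.** *Uniformly in $t\le T$, the random variable*
$$\|\mathfrak e_{12}\|_2+\varepsilon\|\mathfrak j\|_2+\varepsilon\|{:}Y_1Y_2{:}\|_{\mathcal C^{-\alpha}}+\varepsilon\|{:}Y_1Y_2Y_3{:}\|_{H^{-2}} \tag{4.5}$$
*is $O(\varepsilon^{2/5})$ in $L^p(\Omega)$.*

*Proof.* By orthogonality, $\sum_bG_j(s,b)^2\lesssim\sum_k\langle k\rangle^2\lesssim\varepsilon^{-5}$. Hence $\eta|G_j|\lesssim\varepsilon$, which bounds the jumps of $y_j$. Now
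$$\mathfrak e_{12}=\sum_b\int_0^tG_1G_2\,(r_b-1)\,ds+\sum_b\int_0^tG_1G_2\,\big(d[W_b]-r_b\,ds\big).$$
The first term is $O(\varepsilon^{7/5}\varepsilon^{-1})$ by (2.3). The second is a martingale with jumps $O(\varepsilon^2)$ and predictable bracket $\eta^2\sum_b\int G_1^2G_2^2r_b\lesssim\varepsilon$. By (4.1), $\mathfrak e_{12}(t,x)=O(\varepsilon^{2/5})$ in $L^p(\Omega)$.

Next, $|\mathfrak j|\lesssim\varepsilon([y_1]_t+[y_2]_t)$, which is $O(1)$ in $L^p(\Omega)$. Minkowski's inequality gives the claim for the first two terms of (4.5).

Write $\equiv$ for congruence modulo $L^2\mathbb Z\times L\mathbb Z$. The Fourier coefficient of ${:}Y_1\cdots Y_\ell{:}$ at $q$ is a sum of $\ell!$ terms $I_\ell f(t)$ with
$$|f(k^1,\dots,k^\ell)|\lesssim\mathbf 1\{k^1+\dots+k^\ell\equiv q\}. \tag{4.6}$$
Lemma 4.1 and (A.4) therefore give, for every $x\in\mathbb T^2$,
$$\|\Delta_j{:}Y_1Y_2{:}\,(x)\|_{L^p(\Omega)}^2\lesssim\sum_{q\in\mathbb B_\varepsilon,\ |q|\le2^{j+1}}\langle q\rangle^{-1}\lesssim\varepsilon^{-1}2^j.$$
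By (A.3), the third term of (4.5) is $O(\varepsilon^{1/2})$.

For $\ell=3$, (4.6) and (A.4) give $\|f\|_*^2\lesssim\sum_k\langle k\rangle^{-2}\lesssim\varepsilon^{-1}$ for every $q$. Since $\sum_q\langle q\rangle^{-4}<\infty$, the last term is also $O(\varepsilon^{1/2})$. ∎

## 5. Convergence in law of the linearised particle system

Let $Q_\varepsilon={:}B(X_\varepsilon,X_\varepsilon){:}$, where each product in $B$ is replaced by its Wick version.

**Proposition 5.1.** *The triple $(X_\varepsilon,X_\varepsilon,Q_\varepsilon)$ converges in law to $(X,X,Q)$ in*
$$D([0,T],H^{-\alpha})\times L^p([0,T],\mathcal C^{-\alpha})\times L^p([0,T],H^{-\nu}).$$

*Proof.* Fix $n$. The jumps of the martingales $\hat{\mathcal M}(\cdot,k)$, $|k|\le n$, tend to zero uniformly. By (2.3) and orthogonality,
$$\big\langle\hat{\mathcal M}(\cdot,k),\overline{\hat{\mathcal M}(\cdot,l)}\big\rangle_t\to2g(2\pi k_2)^2\,t\,\mathbf 1_{k=l}.$$
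Also $\overline{\hat{\mathcal M}(\cdot,l)}=\hat{\mathcal M}(\cdot,-l)$. Martingales whose jumps vanish uniformly, and whose brackets converge to linear functions, converge to a Brownian motion [EK, Theorem 7.1.4]. Here the limit consists of the Fourier modes of $\sqrt{2g}\int_0^t\partial_2\xi$. Since
$$\hat X_\varepsilon(t,k)=\hat{\mathcal M}(t,k)-A_\varepsilon(k)\int_0^te^{-(t-s)A_\varepsilon(k)}\hat{\mathcal M}(s,k)\,ds,$$
the process $X_\varepsilon^n=\Pi_nX_\varepsilon$ converges in law to the continuous process $X^n$.

Put $Q_\varepsilon^n={:}B(X_\varepsilon^n,X_\varepsilon^n){:}$. By (4.3), (4.4) and Lemma 4.3, it differs from $B(X_\varepsilon^n,X_\varepsilon^n)-\mathbb E(X^n)^2$ by a term that tends to zero in $L^p(\Omega\times[0,T],L^2)$. On trigonometric polynomials of fixed degree, $B$ converges to the ordinary product. Hence $(X_\varepsilon^n,X_\varepsilon^n,Q_\varepsilon^n)$ converges in law to $(X^n,X^n,Q^n)$.

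It remains to remove the truncation, uniformly in $\varepsilon$. For $X_\varepsilon$ this is Lemma 4.2. The kernels (4.6) of $Q_\varepsilon-Q_\varepsilon^n$ are supported on $|k^1|\vee|k^2|>n$. By Lemma 4.1, Minkowski's inequality and (A.4),
$$\big(\mathbb E\|Q_\varepsilon(t)-Q_\varepsilon^n(t)\|_{H^{-\nu}}^p\big)^{2/p}\lesssim\sum_{q\in\mathbb Z^2}\langle q\rangle^{-2-\kappa}\min\big(\langle q\rangle^{-1},n^{-1/2}\big).$$
The right side tends to zero as $n\to\infty$, by dominated convergence. ∎

## 6. Analysis of the non-linear dynamics

On $[0,\vartheta]$, the processes $\varphi_\varepsilon$ and $X_\varepsilon$ have the same jumps, so $v_\varepsilon=\varphi_\varepsilon-X_\varepsilon$ is continuous. The Cauchy–Schwarz inequality gives
$$\|v_\varepsilon\|_\infty\lesssim\varepsilon^{-\alpha}\|v_\varepsilon\|_{H^\gamma}. \tag{6.1}$$
Let $\Xi_\varepsilon(t)$ be $\varepsilon^{1/5}$ plus the sum of (4.5) over all choices of $U_1,U_2,U_3$ in (4.2). By Lemma 4.3, $\Xi_\varepsilon\to0$ in $L^p(\Omega\times[0,T])$.

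**Lemma 6.1.** *Before time $\vartheta\wedge T$,*
$$(\partial_t+A_\varepsilon)v_\varepsilon=aD_1\big(Q_\varepsilon+B(2X_\varepsilon+v_\varepsilon,v_\varepsilon)\big)+\mathrm{Err},$$
*where $\|\mathrm{Err}\|_{H^{-3}}\lesssim\Xi_\varepsilon\,(1+\|v_\varepsilon\|_{H^\gamma})^3$.*

*Proof.* We start from (2.4). The operators $D_1:H^r\to H^{r-2}$ and $D_2:H^r\to H^{r-1}$ are bounded uniformly in $\varepsilon$, so the contributions of $\rho_1$ and $\rho_2$ satisfy the stated bound.

By (4.3), $B(X_\varepsilon,X_\varepsilon)-Q_\varepsilon$ is the sum of a spatial constant, which $D_1$ annihilates, and a term of $L^2$ norm $\lesssim\Xi_\varepsilon$. Moreover, before $\vartheta$,
$$\|\nabla_2\varphi_\varepsilon\|_{H^{-2}}\lesssim\varepsilon\|\varphi_\varepsilon\|_\infty\le\varepsilon^{2/5}. \tag{6.2}$$

It remains to bound $\varepsilon\Gamma(\varphi_\varepsilon)$ in $H^{-2}$. Consider one of its two monomials, and write $v_j=U_jv_\varepsilon$. By (4.3),
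$$\begin{aligned}\prod_{j=1}^3U_j\varphi_\varepsilon={}&\sum_{\rm cyc}\mathfrak c_{12}\,U_3\varphi_\varepsilon\\&+{:}Y_1Y_2Y_3{:}-2\mathfrak j+\sum_{\rm cyc}\big({:}Y_1Y_2{:}\,v_3+\mathfrak e_{12}\,U_3\varphi_\varepsilon\big)\\&+\sum_{\rm cyc}Y_1v_2v_3+v_1v_2v_3.\end{aligned}$$
After multiplication by $\varepsilon$, the second line has $H^{-2}$ norm $\lesssim\Xi_\varepsilon(1+\|v_\varepsilon\|_{H^\gamma})$. This follows from Lemma A.1 and the bound $\varepsilon\|\varphi_\varepsilon\|_\infty\le1$.

Since $\sum_k\langle k\rangle^{-4}<\infty$, the $L^1$ norm controls the $H^{-2}$ norm. By (6.1), the third line therefore contributes at most a constant times
$$\varepsilon\big(\|\varphi_\varepsilon\|_\infty+\|v_\varepsilon\|_\infty\big)\|v_\varepsilon\|_2^2\lesssim\varepsilon^{2/5}(1+\|v_\varepsilon\|_{H^\gamma})^3.$$

In the first line, the coefficients $\varepsilon\mathfrak c_{ij}$ are only bounded. For the monomial $(\nabla_2\mathcal J\varphi_\varepsilon)^3$ this is enough, by (6.2). For the other monomial, $(U_1,U_2,U_3)=(1,\mathsf T_2,\nabla_2\mathcal J)$, and (4.4) gives
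$$\mathfrak c_{13}+\mathfrak c_{23}=-2\mathrm i\sum_k\sin(2\pi\varepsilon k_2)\,\hat{\mathcal J}(k)\,V_t(k)=0,$$
because the summand is odd. The first line thus equals $\mathfrak c_{13}\nabla_2\varphi_\varepsilon+\mathfrak c_{12}\nabla_2\mathcal J\varphi_\varepsilon$, and (6.2) applies again. ∎

*Proof of Theorem 2.2.* Fix $T$. By Skorokhod's representation theorem, we may realise the processes on one probability space so that, almost surely,

- the convergence of Proposition 5.1 holds,
- $\Xi_\varepsilon\to0$ in $L^p([0,T])$,
- $\varepsilon^\alpha\sup_{t\le T}\|X_\varepsilon\|_\infty\to0$.

The remaining variables are adjoined according to their conditional laws. From now on the argument is pathwise, and constants may be random.

Let $v\in C([0,T],H^\gamma)$ be the solution of (3.1), and let $\bar v_\varepsilon$ be its projection on the frequencies in $\mathbb B_\varepsilon$. Then $\bar v_\varepsilon\to v$ in $C([0,T],H^\gamma)$. We claim that
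$$\zeta_\varepsilon:=aD_1\big(Q_\varepsilon+B(2X_\varepsilon+\bar v_\varepsilon,\bar v_\varepsilon)\big)\longrightarrow a\,\partial_1\big(Q+(2X+v)v\big)$$
in $L^p([0,T],H^{-2-\nu})$. Indeed, by Lemma A.1 the maps $B:\mathcal C^{-\alpha}\times H^\gamma\to H^{-\gamma}$ are uniformly bounded. We may therefore replace $X$, $v$ and $Q$ by their approximations $S_jX$, $S_jv$ and $S_jQ$. On trigonometric polynomials of fixed degree, $B$ converges to the product and $D_1$ converges to $\partial_1$. This proves the claim.

Let $z_\varepsilon$ solve $(\partial_t+A_\varepsilon)z_\varepsilon=\zeta_\varepsilon$ with $z_\varepsilon(0)=\varphi_\varepsilon(0)$. By (2.6), the estimate (3.5) holds for $A_\varepsilon$ uniformly in $\varepsilon$. Since the symbols converge, the same density argument shows that $z_\varepsilon\to v$ in $C([0,T],H^\gamma)$.

Put $d_\varepsilon=\|v_\varepsilon-v\|_{H^\gamma}$. Let $T_\varepsilon$ be the minimum of $T$, $\vartheta$ and the first time at which $d_\varepsilon\ge1$. Apply (3.5) to $v_\varepsilon-z_\varepsilon$, using Lemmas 6.1 and A.1. For $t\le T_\varepsilon$ this gives
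$$d_\varepsilon(t)^p\le o(1)+C\int_0^t\big(1+\|X_\varepsilon(s)\|_{\mathcal C^{-\alpha}}\big)^p\,d_\varepsilon(s)^p\,ds.$$
The processes $X_\varepsilon$ are bounded in $L^p([0,T],\mathcal C^{-\alpha})$, so Gronwall's lemma yields $\sup_{t\le T_\varepsilon}d_\varepsilon(t)\to0$.

By (6.1) and the bound on $\|X_\varepsilon\|_\infty$, we also have $\|\varphi_\varepsilon(T_\varepsilon)\|_\infty\le C\varepsilon^{-\alpha}$. For small $\varepsilon$ this is less than $\varepsilon^{-3/5}$. Neither stopping condition is then met at $T_\varepsilon$, so $T_\varepsilon=T$.

Since $X$ is continuous, $X_\varepsilon\to X$ uniformly on $[0,T]$ in $H^{-\alpha}$. Hence $\varphi_\varepsilon=X_\varepsilon+v_\varepsilon$ converges to $X+v=\varphi$ in the same sense. As $T$ is arbitrary, the theorem follows. ∎

*Proof of Corollary 2.3.* The right side of (3.1) has no Fourier modes with $k_1=0$. Thus $\psi_\ell=\hat\varphi(\cdot,(0,\ell))$ solves
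$$d\psi_\ell=-4\pi^2\ell^2(\tau+\pi^2\ell^2)\,\psi_\ell\,dt+2\pi\mathrm i\ell\sqrt{2g}\,d\mathsf B_\ell,$$
where the $\mathsf B_\ell$ are independent complex Brownian motions with $\mathbb E|\mathsf B_\ell(t)|^2=t$. Together with Theorem 2.2, this proves the first part.

For the second part, let $q=(1,0)$. Then $\hat X(\cdot,q)=0$ and $\hat\varphi_0(q)=0$, so
$$\hat\varphi(t,q)=2\pi\mathrm ia\int_0^te^{-4\pi^2a^2(t-s)}\,(v^2+2Xv+Q)^\wedge(s,q)\,ds.$$
As $s\downarrow0$, we have $v(s)\to\varphi_0$ in $H^\gamma$ and $X(s)\to0$ in $\mathcal C^{-\alpha}$. By (A.4) and dominated convergence,
$$\mathbb E|\hat Q(s,q)|^2=2\sum_{k+l=q}\mathbb E|\hat X(s,k)|^2\,\mathbb E|\hat X(s,l)|^2\to0.$$
The claim follows because the Fourier coefficient of $\varphi_0^2$ at $q$ is $1/2$. ∎

## Appendix A. Anisotropic Besov spaces

Choose a smooth even function $\chi$ on $\mathbb R^2$ that equals $1$ on $\{|k|\le1\}$ and is supported in $\{|k|\le2\}$. Let $S_j$ be the Fourier multiplier with symbol $\chi(4^{-j}k_1,2^{-j}k_2)$. Put $\Delta_0=S_0$ and $\Delta_j=S_j-S_{j-1}$ for $j\ge1$. The symbol of the latter is supported in $2^{j-1}\le|k|\le2^{j+1}$. The space $\mathcal C^r$ is the completion of the trigonometric polynomials for the norm $\sup_j2^{jr}\|\Delta_jf\|_{L^\infty(\mathbb T^2)}$.

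The operators $S_j$ are uniformly bounded on every $L^q(\mathbb T^2)$. For $q\le q'$ and $t\le T$, we have
$$\|\Delta_jf\|_{q'}\lesssim2^{3j(1/q-1/q')}\|\Delta_jf\|_q, \tag{A.1}$$
$$\|\partial_1e^{-tA}\Delta_jf\|_q\lesssim4^je^{-c16^jt}\|\Delta_jf\|_q. \tag{A.2}$$
These are the usual Bernstein and semigroup estimates [BCD, Lemmas 2.1 and 2.4], with the dilation $(k_1,k_2)\mapsto(4^jk_1,2^jk_2)$ in place of the isotropic one. They follow by rescaling the kernels, periodising and applying Young's inequality. For (A.2), note that $16^{-j}A(4^jk_1,2^jk_2)$ is uniformly smooth on a fixed annulus, and bounded below there for large $j$. The remaining $j$ involve only finitely many modes.

By (A.1), $H^\gamma\subset\mathcal C^{-\alpha}\cap L^4$. Also by (A.1), any random $f$ satisfies, for every $1\le q<\infty$,
$$\mathbb E\|f\|_{\mathcal C^{-\alpha}}^q\le C_q\sum_j2^{(3-\alpha q)j}\sup_{x\in\mathbb T^2}\mathbb E|\Delta_jf(x)|^q. \tag{A.3}$$

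The two remaining estimates hold both on $\mathbb T^2$ and on $\Lambda_\varepsilon$. In the second case, frequencies lie in $\mathbb B_\varepsilon$ and are added modulo $L^2\mathbb Z\times L\mathbb Z$. The triangle inequality remains valid, because each element of $\mathbb B_\varepsilon$ has minimal length in its class. First, for $n\ge0$,
$$\sum_{k+l=q,\ |k|\vee|l|\ge n}\langle k\rangle^{-2}\langle l\rangle^{-2}\lesssim\min\big(\langle q\rangle^{-1},(1+n)^{-1/2}\big). \tag{A.4}$$
Indeed, by symmetry we may restrict to $|l|\ge|k|$, and then $|l|\ge|q|/2$. The sum is thus $\lesssim\sum_k\langle k\rangle^{-2}(\langle k\rangle\vee\langle q\rangle)^{-2}\lesssim\langle q\rangle^{-1}$. The other bound follows from the Cauchy–Schwarz inequality.

**Lemma A.1.** *We have $\|fh\|_{H^{-\gamma}}\lesssim\|f\|_{\mathcal C^{-\alpha}}\|h\|_{H^\gamma}$, both for the product on $\mathbb T^2$ and, uniformly in $\varepsilon$, for the product on $\Lambda_\varepsilon$.*

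*Proof.* Let $f,h,\psi$ be trigonometric polynomials, with frequencies in $\mathbb B_\varepsilon$ in the second case. By the triangle inequality, the average of $\Delta_if\,\Delta_jh\,\Delta_l\psi$ vanishes unless $i\le(j\vee l)+3$. The average of $fh\psi$ is therefore bounded by a constant times
$$\|f\|_{\mathcal C^{-\alpha}}\sum_{j,l}2^{\alpha(j\vee l)}\|\Delta_jh\|_2\|\Delta_l\psi\|_2\lesssim\|f\|_{\mathcal C^{-\alpha}}\|h\|_{H^\gamma}\|\psi\|_{H^\gamma},$$
since $\alpha<\gamma$. We conclude by duality and density. ∎
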